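\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\gk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gn}{\mathfrak n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Maximal Averages over Higher Rank Spheres and Pointwise Ergodic Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp analogue of Stein's spherical maximal theorem on an irreducible symmetric space of noncompact type, of dimension $n$ and rank $r\ge2$. When the vector radius ranges over a regular cone with interior, the maximal operator is bounded on $L^p$ exactly for $p>n/(n-r)$. We obtain a pointwise ergodic theorem in the same optimal range for every simple Lie group of higher rank. For the dilates of one regular orbit in the tangent space, we show that the sharp range is $p>1+1/(n-r)$.
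\end{abstract}

\maketitle

\section{Introduction}

Given a function on $\R^n$, one may form at each point the supremum of its averages over all spheres centred there. Stein \cite{St} for $n\ge3$, and Bourgain \cite{B2} for $n=2$, proved that this operation is bounded on $L^p$ precisely when
\begin{equation}\label{stein}
p>n/(n-1).
\end{equation}
Versions for hyperbolic spaces are due to El Kohen \cite{EK} and Ionescu \cite{Io}; see \cite{DP} for recent work in rank one. Nevo \cite{N1} and Nevo--Stein \cite{NS} carried the theory over to measure preserving actions of simple groups of real rank one. For $n\ge3$ they obtain a pointwise ergodic theorem for spheres in the range (\ref{stein}).

Now let $G$ be a connected noncompact simple Lie group with finite center, and let $S=G/K$ have dimension $n$ and rank $r$. The relative position of two points of $S$ is a vector $H$ in the closure of a Weyl chamber $\ga^+$, and the sphere of radius $H\in\ga^+$ has codimension $r$. (See $\mathsection$\ref{notation} for notation.) The spherical averages on $S$ and on its tangent space $\p$ are
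\[
A_Hf(gK)=\int_Kf(gk e^HK)\,dk,\qquad A^0_Hf(x)=\int_Kf(x+\mathrm{Ad}(k)H)\,dk.
\]
If $G$ acts on the right on a measure space, we put $A_Hf(x)=\int_K\int_Kf(xke^Hk')\,dk\,dk'$.

In higher rank, averages over balls were treated by Margulis, Nevo and Stein \cite{MNS}, but much less is known about the singular averages $A_H$; see the survey \cite{N2}. The closest result is that of Cowling and Nevo \cite{CN}. For complex groups, where spherical functions are elementary, they obtain maximal and ergodic theorems along regular rays for $p$ above an exponent depending on $G$. We know of no sharp result on an irreducible space of higher rank. Our first theorem determines the analogue of (\ref{stein}) on all of them.

\begin{thm}\label{main}
Let $r\ge2$, let $\cC\subset\ga^+$ be the cone generated by a compact subset of $\ga^+$, and put $p_0=n/(n-r)$. The operator $\cM f=\sup_{H\in\cC}|A_Hf|$ is bounded on $L^p(S)$ for $p>p_0$, and from $L^{p_0,1}(S)$ to $L^{p_0,\infty}(S)$. If $\cC$ has nonempty interior, it is unbounded on $L^p(S)$ for $p\le p_0$. The same statements hold for $A_H^0$ on $\p$.
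\end{thm}

\begin{thm}\label{ergodic}
With the same notation, let $G$ act ergodically on a standard probability space, preserving the measure. For $p_0<p<\infty$ there is $c>0$ such that
\[
\Big\|\sup_{H\in\cC}e^{c|H|}\Big|A_Hf-\int f\Big|\,\Big\|_p\ll\|f\|_p .
\]
In particular, $A_Hf\to\int f$ almost everywhere as $H\to\infty$ in $\cC$. If $\cC$ has nonempty interior, this convergence fails for some action and some $f\in L^{p_0}$.
\end{thm}

The exponent $p_0$ is the one that (\ref{stein}) would give for a product of $r$ spheres in $\R^{n/r}$ with independent radii. Marshall \cite{Ma} found the same product behaviour for the $L^p$ norms of joint eigenfunctions, and we obtain it by his method, with the roles of space and frequency exchanged.

The regularity of $\cC$ cannot be dropped. Let $G=SL(k,\R)$, so that $\p$ consists of the traceless symmetric matrices, and consider the singular orbit $\{vv^T-I/k:|v|=1\}$. Let $f$ be the indicator function of the slab $|x_{11}|\le\delta$ in a large ball. Dilating the orbit by $kx_{11}$ produces an average $\gg\delta^{1/2}$ for all $x$ in a fixed open set. Boundedness therefore requires $p\ge2$, whereas $p_0=1+2/k$.

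If $\cC$ is a single ray one expects a larger range of $p$. We determine it on $\p$ by combining an induction on the rank with decoupling.

\begin{thm}\label{ray}
Let $r\ge2$ and $H\in\ga^+$. The operator $f\mapsto\sup_{t>0}|A^0_{tH}f|$ is bounded on $L^p(\p)$ if and only if $p>1+1/(n-r)$.
\end{thm}

For $SL(k,\R)$ we are averaging over the symmetric matrices with a given simple spectrum. The Fourier transform of this measure decays like $|\xi|^{-(k-1)/2}$ in the worst directions, so the general theorem of Rubio de Francia \cite{Ru} gives $p>1+1/(k-1)$. Theorem \ref{ray} gives $p>1+2/(k^2-k)$. We do not determine the sharp exponent for a single ray on $S$ or in an action.

\subsection{Expansions of Spherical Functions}

Our information on the spherical functions $\varphi_\nu$ is expressed in terms of the weight
\[
V(\xi)=\prod_{\alpha\in\Delta^+}(1+|\alpha(\xi)|)^{m_\alpha},\qquad\xi\in\ga .
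\]

\begin{thm}\label{phi}
Let $\nu\in\ga_{\mathbb C}$ satisfy $\im\nu\in\conv(W\rho)$.

(a) Let $B'\subset\ga^+$ be compact and $T_0>0$. For $H\in B'$ and $0<\tau\le T_0$ we have
\[
\varphi_\nu(e^{\tau H})=\sum_{w\in W}e^{i\tau\langle\re\nu,wH\rangle}a_w(\nu,\tau,H),\qquad\partial_H^\beta a_w\ll_\beta V(\tau\re\nu)^{-1/2}.
\]

(b) For $0<\epsilon<1$ there is $T_0$ such that, for $H$ within distance $2$ of $\{H_0\in\cC:|H_0|\ge T_0\}$, we have $\varphi_\nu(e^H)=\sum_we^{i\langle\re\nu,wH\rangle}a_w(\nu,H)$ with
\[
\partial_H^\beta a_w\ll_{\beta,\epsilon}V(\re\nu)^{-1/2}\exp\Big(\max_{w'\in W}|\langle\im\nu,w'H\rangle|-\rho(H)+\epsilon|H|\Big).
\]
The $a_w$ are Borel in $\nu$, and the constants do not depend on $\nu$ or $\tau$.
\end{thm}

These expansions are close to known ones. For fixed $\tau$, the size estimate in (a) goes back to Duistermaat, Kolk and Varadarajan \cite[Theorem 11.1]{DKV}. An expansion of the underlying integrals, with derivatives in the regular variable, is deduced from Marshall's normal form by Harris, Hou and Huang \cite[$\mathsection$3]{HHH}. Part (b) rests on an argument of Gangolli \cite{Ga}. We give proofs in $\mathsection$\ref{spherical}.

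\section{Maximal inequalities for cones}\label{cones}

\subsection{Notation}\label{notation}

\subsubsection{Lie algebras}
Let $\g=\gk+\p$ be the Cartan decomposition, and $\ga\subset\p$ a maximal abelian subspace, identified with its dual by the Killing form. Let $\Delta^+$ be the positive roots, $m_\alpha$ their multiplicities, $\rho=\frac12\sum m_\alpha\alpha$, $\ga^+$ the open chamber, and $W$ the Weyl group. We write $kH$ for $\mathrm{Ad}(k)H$, and set
\[
m=n-r=\sum_{\alpha\in\Delta^+}m_\alpha,\qquad\sigma=r/m .
\]
Then $p_0=1+\sigma$, and $\sigma<1$ when $r\ge2$. We recall that the Cartan projection $S\to\overline{\ga^+}$ is $1$-Lipschitz.

\subsubsection{Spectral theory}
Let $\Omega$ be either the probability space of Theorem \ref{ergodic} or $G$ itself; the second case contains $S$. Put $Ef=\int f$ in the first case and $Ef=0$ in the second. Suprema over $H$ are taken over countable dense sets. This changes nothing for functions that are continuous along orbits, and the usual approximation argument then applies to general $f\in L^p$.

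A compactly supported $K$-biinvariant measure $\kappa$ acts by $f\mapsto\int f(xg)\,d\kappa(g)$. This operator factors through $L^2(\Omega)^K$, where the spectral theorem realises it as multiplication by $\widehat\kappa(\nu)=\int\varphi_\nu\,d\kappa$. Here $\nu$ runs over Borel representatives for the parameters of positive definite spherical functions, so that $\im\nu\in\conv(W\rho)$. We let $\mu_f$ be the spectral measure of the $K$-average of $f$. By Cowling's quantitative property (T) \cite{Co}, there is $\delta_0>0$ such that
\begin{equation}\label{gap}
\im\nu\in(1-\delta_0)\conv(W\rho)\quad\text{on the spectrum of }\ker E.
\end{equation}
By the Paley--Wiener theorem \cite{Ga}, a $W$-invariant Paley--Wiener function of type $R$ equals $\widehat\kappa$ for a smooth $\kappa$ supported in the ball of radius $R$. Moreover,
\begin{equation}\label{inversion}
\kappa(g)=\int_\ga\widehat\kappa(\nu)\overline{\varphi_\nu(g)}|\mathbf c(\nu)|^{-2}d\nu,\qquad|\mathbf c(\nu)|^{-2}\ll V(\nu).
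\end{equation}
We let $M_{\rm loc}$ be the maximal operator on $\Omega$ over biinvariant balls of bounded radius. It has weak type $(1,1)$, by the Vitali lemma and local transference.

\subsection{An Outline of the Proof}

In rank one we split the frequencies into shells $|\nu|\sim N$. The part of $A_H$ belonging to a shell has a kernel of size $N$, and its maximal function has $L^2$ norm $N^{1-n/2}$. Balancing these gives (\ref{stein}). In higher rank the same decomposition is wasteful, as $\varphi_\nu$ decays slowly when $\nu$ is near a wall.

The argument of \cite[$\mathsection$2]{Ma} meets the corresponding difficulty in the space variable. It decomposes according to the sizes of the roots, uses two factors of the spherical function bound to cancel a Jacobian, and shows by counting roots that the walls contribute little. We do this in $\nu$, where the Jacobian is the Plancherel density. Following \cite{HHH}, we group the pieces by the size of the product of the roots. The region $V\sim2^j$ will give a kernel bounded by its volume, and an $L^2$ maximal norm bounded by $(2^{-j}\cdot\text{volume})^{1/2}$.

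\subsection{Partitions of Unity}

The volume estimate below is due to Clerc \cite[$\mathsection$6]{Cl}. The root count in its proof plays the role of the convexity argument in \cite{Ma}.

\begin{lem}\label{volume}
The set $\{V\le\Lambda\}$ has volume $\ll\Lambda^\sigma$. If $r\ge2$, then $V(\xi)\gg|\xi|^2$.
\end{lem}

\begin{proof}
We may take $\xi\in\ga^+$, and order the simple roots so that the numbers $x_i=\alpha_i(\xi)$ decrease. For $j<r$, let $h_j$ be the total multiplicity of the positive roots outside the span of $\alpha_{j+1},\dots,\alpha_r$, and let $\Pi_j$ be the projection to the orthogonal complement of this span. As $W$ acts irreducibly, $\sum m_\alpha\,\alpha\otimes\alpha/|\alpha|^2$ is the scalar $m/r$. Hence
\[
jm/r=\sum_{\alpha\in\Delta^+}m_\alpha|\Pi_j\alpha|^2/|\alpha|^2<h_j .
\]
The inequality is strict because some root lies in neither the kernel nor the image of $\Pi_j$. Thus $h_j\ge(jm+1)/r$. In particular $h_1\ge2$, which gives the second claim. We also obtain
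\[
\prod_\alpha\alpha(\xi)^{m_\alpha}\ge x_r^m\prod_{j<r}(x_j/x_{j+1})^{h_j}\ge(x_1\cdots x_r)^{m/r}(x_1/x_r)^{1/r}.
\]
Consider the dyadic boxes in the $x_i$ that meet $\{\prod\alpha^{m_\alpha}\le1\}$ and have $x_1/x_r\sim2^l$. Each has volume $\ll2^{-l/m}$, and up to dyadic dilation there are $O((1+l)^r)$ of them. It follows that $\{\prod|\alpha|^{m_\alpha}\le1\}$ has finite volume, and homogeneity gives the first claim.
\end{proof}

Let $B=\{H\in\cC:1/2\le|H|\le1\}$, and choose $0<\epsilon_0<1$ so that the closed $\epsilon_0$-neighbourhood $B'$ of $B$ lies in $\ga^+$. Let $\phi$ be a radial Paley--Wiener function of type $\epsilon_0$ with $\int\phi=1$ and $\phi(0)>0$. Define
\[
\chi_{-1}=\phi/\phi(0),\qquad\chi_j'=\phi*1_{\{2^j\le V<2^{j+1}\}},\qquad\chi_j=\chi_j'-\chi_j'(0)\chi_{-1}\quad(j\ge0).
\]
These are $W$-invariant Paley--Wiener functions of type $\epsilon_0$, and $\sum_{j\ge-1}\chi_j=1$.

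Put $\omega_j=\min(V/2^j,2^j/V)$. We have $V(\xi+\eta)\le V(\xi)V(\eta)$, and $\phi$ decays faster than any power of $V$. It follows that $\chi_j(\zeta)$ and its gradient are $O(\omega_j(\re\zeta)^2)$ when $\im\zeta$ is bounded. As $\chi_j(0)=0$ for $j\ge0$, this gives
\begin{equation}\label{chi}
\chi_j(\zeta)\ll\min(1,|\zeta|)\,\omega_j(\re\zeta)^2\qquad(j\ge0),
\end{equation}
and the same holds for $j=-1$ without the first factor. Lemma \ref{volume} and $\sigma<1$ imply that
\begin{equation}\label{omega}
\int_\ga\omega_j\ll2^{\sigma j},\qquad\int_\ga V^{-1}\omega_j^2\ll2^{(\sigma-1)j}.
\end{equation}

\subsection{Bounds for Truncated Averages}

Choose $0<\delta<1$ with $\delta_0\rho(H)\ge2\delta|H|$ on $\cC$. Put $\epsilon=\sigma\delta/4$, and let $T_0$ be given by Theorem \ref{phi}(b). Let $P_{j,\tau}$ be the operator with multiplier $\chi_j(\tau\nu)$. With $\tau$ running over the numbers $2^{-i}T_0$, $i\ge0$, and with $H_0\in\cC$ of length $T\ge T_0$, define
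\[
\cM_jf=\sup_\tau\sup_{H\in B}|A_{\tau H}P_{j,\tau}f|,\qquad\cM_{j,H_0}f=\sup_{|H-H_0|\le1}|A_HP_{j,1}(f-Ef)|.
\]

\begin{prop}\label{pieces}
For $j\ge-1$ we have
\begin{equation}\label{L1}
\cM_jf\ll2^{\sigma j}M_{\rm loc}f,\qquad\|\cM_{j,H_0}f\|_1\ll e^{2\epsilon T}2^{\sigma j}\|f\|_1,
\end{equation}
and, with $j\ge0$ in the first inequality,
\begin{equation}\label{L2}
\|\cM_jf\|_2\ll2^{(\sigma-1)j/2}\|f\|_2,\qquad\|\cM_{j,H_0}f\|_2\ll e^{-\delta T}2^{(\sigma-1)j/2}\|f\|_2 .
\end{equation}
\end{prop}

\begin{proof}[Proof assuming Theorem \ref{phi}]
Let $H\in B$. The kernel of $A_{\tau H}P_{j,\tau}$ is supported on the double cosets $Ke^{\tau H'}K$ with $|H'-H|\le\epsilon_0$, so that $H'\in B'$. By (\ref{inversion}), its value there is
\[
\int_\ga\chi_j(\tau\nu)\varphi_\nu(e^{\tau H})\overline{\varphi_\nu(e^{\tau H'})}|\mathbf c(\nu)|^{-2}d\nu .
\]
The product of the two spherical functions is $\ll V(\tau\nu)^{-1}$, while $|\mathbf c(\nu)|^{-2}\ll\tau^{-m}V(\tau\nu)$. The kernel is therefore $\ll\tau^{-n}\int|\chi_j|\ll\tau^{-n}2^{\sigma j}$. It is supported in a ball of radius $2\tau$, which proves the first bound in (\ref{L1}).

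If $|H-H_0|\le1$, the same calculation with Theorem \ref{phi}(b) bounds the kernel of $A_HP_{j,1}$ by $O(e^{2\epsilon T-2\rho(H_0)}2^{\sigma j})$. All these kernels are supported on the double cosets $Ke^{H'}K$ with $|H'-H_0|\le2$, whose union has measure $\ll e^{2\rho(H_0)}$. This proves the second bound.

For (\ref{L2}), fix $\tau$ and tile $\ga$ by unit cubes $Q$ with centers $\xi_Q$. Let $f_Q$ be the spectral component of $P_{j,\tau}f$ on which $\tau\re\nu\in Q$. After multiplication by $e^{-i\langle\xi_Q,wH\rangle}$, the $w$th term in Theorem \ref{phi}(a) has all its $H$-derivatives $\ll V(\xi_Q)^{-1/2}$ on the spectrum of $f_Q$. We apply the Sobolev inequality $\sup_B|F|^2\ll\sum_{|\beta|\le r}\int_{B'}|\partial^\beta F|^2$ to each term, and integrate over $\Omega$. This gives
\[
\big\|\sup_{H\in B}|A_{\tau H}f_Q|\,\big\|_2\ll V(\xi_Q)^{-1/2}\|f_Q\|_2 .
\]
The functions $V$ and $\omega_j$ vary by bounded factors on unit cubes. Cauchy--Schwarz, (\ref{chi}) and (\ref{omega}) therefore give, for $j\ge0$,
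\begin{align*}
\big\|\sup_{H\in B}|A_{\tau H}P_{j,\tau}f|\,\big\|_2^2&\ll\sum_Q\frac{\omega_j(\xi_Q)^2}{V(\xi_Q)}\ \sum_Q\frac{\|f_Q\|_2^2}{\omega_j(\xi_Q)^2}\\
&\ll2^{(\sigma-1)j}\int\min(1,|\tau\nu|)\,\omega_j(\tau\re\nu)\,d\mu_f(\nu).
\end{align*}
The sum of the last integrand over $\tau$ is bounded. Indeed, when $|\tau\re\nu|\le1$ we have $|\tau\nu|\le|\tau\re\nu|+O(\tau)$, and when $|\xi|\ge1$ we have $V(2\xi)\ge(1+c)V(\xi)$ for a fixed $c>0$. This proves the first bound in (\ref{L2}).

The second follows from the same argument with $\tau=1$, and no sum over $\tau$ is needed. Theorem \ref{phi}(b) and (\ref{gap}) supply the additional factor $e^{(\epsilon-2\delta)T}\le e^{-\delta T}$.
\end{proof}

\subsection{Summation of the Bounds}

We use Bourgain's interpolation argument \cite{B1}. Let $f$ be the indicator function of a set of finite measure $|F|$, and let $0<\lambda\le1$. We estimate the terms $j\le J$ by (\ref{L1}), and the terms $j>J$ by (\ref{L2}). Taking $2^J=1/\lambda$ gives
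\[
\Big|\Big\{\sup_{H\in\cC,\,|H|\le T_0}|A_Hf|>\lambda\Big\}\Big|\ll\big(2^{\sigma J}\lambda^{-1}+2^{(\sigma-1)J}\lambda^{-2}\big)|F|\ll\lambda^{-p_0}|F|.
\]
For large radii the splitting is valid for any real $J$, and we take $2^J=e^{-\delta T}/\lambda$. This gives
\begin{align*}
\Big|\Big\{\sup_{|H-H_0|\le1}|A_Hf-Ef|>\lambda\Big\}\Big|&\ll\big(e^{2\epsilon T}2^{\sigma J}\lambda^{-1}+e^{-2\delta T}2^{(\sigma-1)J}\lambda^{-2}\big)|F|\\
&\ll e^{-\sigma\delta T/2}\lambda^{-p_0}|F|.
\end{align*}
Let $H_0$ run over a maximal $1$-separated subset of $\{H\in\cC:|H|\ge T_0\}$, which has polynomial growth. As $L^{p_0,\infty}$ is normable, we may sum these estimates to obtain the endpoint bound in Theorem \ref{main}. For $p_0<p<\infty$, we interpolate each of them with the trivial $L^\infty$ bound. The operator attached to $H_0$ then has $L^p$ norm $\ll e^{-2cT}$ for some $c=c(p)>0$. Summing gives the remaining bounds on $S$, and the inequality of Theorem \ref{ergodic}.

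To pass to $\p$, let $f\in C_c(\p)$ and put $f_\tau(e^xK)=f(x/\tau)$. Then $A_{\tau H}f_\tau(e^{\tau x}K)\to A^0_Hf(x)$ as $\tau\to0$. The bounds on $\p$ follow by rescaling and Fatou's lemma.

\subsection{Sharpness}\label{sharp}

We adapt Stein's example. Let $u(s)=s^{-m}/\log(1/s)$ for small $s>0$, and $u(s)=0$ otherwise. The function $f=u(\dist(\cdot,eK))$ lies in $L^p(S)$ for $p\le p_0$. Its integral over any $m$-dimensional submanifold through $eK$ diverges, so $A_Hf(ke^{-H}K)=\infty$ for $H\in\ga^+$. If $\cC$ has interior, $\cM f$ is therefore infinite on an open set. The same example works on $\p$.

Let $\Gamma$ be a cocompact lattice, and sum $f$ over $\Gamma$ to obtain a function in $L^{p_0}(\Gamma\backslash G)$. Every point of $S$ is a bounded distance from the orbit of $eK$, and $\cC$ contains arbitrarily large balls. At each point of $\Gamma\backslash G$ the averages are therefore infinite for an unbounded set of $H$ in the interior of $\cC$, and by Fatou's lemma they are unbounded near each such $H$. This completes the proofs of Theorems \ref{main} and \ref{ergodic}.

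\section{Dilates of a single orbit}

For $b\in C^\infty(K)$ and $\xi\in\p$, define
\[
I(\xi,H;b)=\int_Ke^{i\langle\xi,kH\rangle}b(k)\,dk .
\]
We write $\|\cdot\|_{M_q}$ for the norm of a Fourier multiplier on $L^q$. Theorem \ref{ray} will follow from a smoothing estimate, in which we allow $r=1$.

\begin{prop}\label{smoothing}
Let $\g$ be simple, $H\in\ga$ regular, $m+1\le q<\infty$, and $\psi\in C_c^\infty(\p\setminus0)$. For $N\ge1$ and $\epsilon>0$ we have
\[
\|\psi(\xi)I(N\xi,H;b)\|_{M_q}\ll_\epsilon N^{-m/q+\epsilon},
\]
uniformly for $b$ in bounded subsets of $C^\infty(K)$.
\end{prop}

By linearity, the constant is then controlled by finitely many derivatives of $b$. The use of decoupling for such estimates, and the iteration in Lemma \ref{decouple}, come from the work of Pramanik and Seeger \cite{PS} on curves. The angular scale $N^{-1/2}$ is that of Seeger, Sogge and Stein \cite{SSS}.

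\subsection{Levi Subalgebras}\label{levi}

Let $0\ne\xi_0\in\ga$, and let $\mathfrak l=\gk_L+\p_L$ be its centraliser. The orthogonal complements $\gk^L\subset\gk$ and $\p^L\subset\p$ have the same dimension $d$, and $[\gk^L,\p_L]\subset\p^L$. Write $\p_L=\mathfrak z\oplus\p_1\oplus\dots\oplus\p_s$, where $\mathfrak z$ is central and the $\p_j$ belong to the noncompact simple factors of $\mathfrak l$. The connected group $K_L$ with Lie algebra $\gk_L$ acts on $\p_L$ through the product $K_1\times\dots\times K_s$ of the isotropy groups. If $\p_j$ has rank $r_j$ and dimension $m_j+r_j$, then $\sum r_j<r$ and
\begin{equation}\label{count}
m=d+m_1+\dots+m_s .
\end{equation}
The following lemma holds for all semisimple $\g$, and is proved in $\mathsection$\ref{spherical}.

\begin{lem}\label{descent}
Let $H$ vary in a compact regular set. For $\eta\in\p_L$ near $\xi_0$ and $N\ge1$,
\[
I(N\eta,H;b)=N^{-d/2}\sum_{w\in W}\int_{K_1\times\dots\times K_s}e^{iN\langle\eta,\kappa wH\rangle}b_w(\kappa,\eta,H,N)\,d\kappa+O(N^{-\infty}).
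\]
All derivatives of $b_w$ in $(\kappa,\eta,H)$ are bounded, and those of the error are $O(N^{-\infty})$. This is uniform for $b$ in bounded sets, and extends to derivatives in any parameters on which $b$ depends smoothly.
\end{lem}

\subsection{A Decoupling Inequality}

Let $\mathbf Q:\R^d\to\R^l$ be a tuple of quadratic forms. Call $(c,e,l')$ \emph{attainable} if there are a subspace $\mathcal Y\subset\R^l$ of dimension $l'$ and a subspace of $\R^d$ of codimension $c$, on which all the forms $\langle Y,\mathbf Q\rangle$, $Y\in\mathcal Y$, are functions of the same $e$ independent linear forms. Put
\[
\gamma=\min\Big\{\frac{q-2}4(2c+e)+l-l':(c,e,l')\text{ attainable}\Big\}.
\]
We use the $\ell^qL^q$ case of the theorem of Guo, Oh, Zhang and Zorin-Kranich.

\begin{thm}[{\cite[Theorem 1.1]{GOZZ}}]\label{gozz}
Let $2\le q<\infty$ and $R\ge1$. Let $\{x_i\}\subset[-1,1]^d$ be $R^{-1}$-separated, and let $F_i$ have Fourier support in $\{(x,y):|x-x_i|\le C/R,\ |y-\mathbf Q(x)|\le C/R^2\}$. Then
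\[
\Big\|\sum F_i\Big\|_q\ll_{\mathbf Q,q,C,\epsilon}R^{d(1-2/q)-2\gamma/q+\epsilon}\Big(\sum\|F_i\|_q^q\Big)^{1/q}.
\]
\end{thm}

By Fubini's theorem we may add frequency variables on which there is no constraint. For $l=0$ the inequality holds with $\gamma=0$, by interpolation between $L^2$ and $L^\infty$.

For $J\subset\{1,\dots,s\}$, let $\p_J$, $m_J$ and $r_J$ be the sums of the $\p_j$, $m_j$ and $r_j$ over $J$. Define $\mathbf Q_J:\gk^L\to\p_J$ by $\mathbf Q_J(X)=\frac12\pr_{\p_J}[X,[X,\xi_0]]$.

\begin{lem}\label{gamma}
If $\g$ is simple and $q\ge m+1$, then $\mathbf Q_J$ has $\gamma\ge m_J$.
\end{lem}

\begin{proof}
We may assume $J\neq\emptyset$. Let $\vartheta$ be the Cartan involution, $(\,,)$ the associated inner product, and $\gn$ the sum of the positive eigenspaces of $\ad\xi_0$. Every $X\in\gk^L$ is uniquely of the form $Z+\vartheta Z$ with $Z\in\gn$, and for $Y\in\p_J$ we have
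\[
\langle Y,\mathbf Q_J(X)\rangle=-\tfrac12\langle[X,Y],[X,\xi_0]\rangle=-([Y,Z],[\xi_0,Z]).
\]
With respect to the positive form $(Z,[\xi_0,Z])$, this quadratic form is represented by $-\ad Y|_\gn$. It is traceless because $Y\in[\mathfrak l,\mathfrak l]$. It is nonzero when $Y\ne0$, because $\gn$ and $\vartheta\gn$ generate $\g$.

Let $(c,e,l')$ be attainable, and put $x=l'-r_J$. As $l=m_J+r_J$, it suffices to show that
\begin{equation}\label{needed}
4x\le(m-1)(2c+e).
\end{equation}
We may assume $l'>0$. By (\ref{count}) we have $x\le m_J\le m-d\le m-1$, which settles the case $2c+e\ge4$.

Suppose that $2c+e\le3$. The space of all quadratic forms that satisfy the condition imposed on $\mathcal Y$ has dimension $e(e+1)/2$ if $c=0$, and $d+e$ if $c=1$. It contains the square of a nonzero linear form, which is not traceless, so $l'$ is strictly smaller than this dimension. In particular $2c+e\ge2$.

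If $c=1$ or $(c,e)=(0,2)$, then $l'\le d$, and so $x\le d-1$. Adding $x\le m-d$ gives $2x\le m-1$, which proves (\ref{needed}). If $(c,e)=(0,3)$, then $x\le4$ and $d\ge3$, so that $4x\le3(x+2)\le3(m-1)$.
\end{proof}

\subsection{Proof of Proposition \ref{smoothing}}

We use induction on $r$. When $r=1$ we have $s=0$, and no inductive hypothesis is needed. By a partition of unity and conjugation by $K$, we may assume that $\psi$ is supported in as small a neighbourhood of a point $0\neq\xi_0\in\ga$ as we wish, depending on $\epsilon$. Near $\xi_0$ we have smooth coordinates
\[
\xi=e^X\eta,\qquad X\in\gk^L,\quad\eta\in\p_L,
\]
and we let $\eta_j$ be the component of $\eta$ in $\p_j$. Let $R$ be a large integer depending on $\epsilon$ and $\xi_0$. We assume that $|X|,|\eta-\xi_0|<R^{-2}$ on the support of $\psi$, and that $N$ is large.

We insert radial dyadic cutoffs $\beta_j(\eta_j/\theta_j)$ with $1/N\le\theta_j\le1$. These restrict to $\theta_j/2\le|\eta_j|\le2\theta_j$, or to $|\eta_j|\le2/N$ when $\theta_j=1/N$. There are $O(\log^sN)$ choices of the $\theta_j$, and we fix one.

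Consider nested grids in $\gk^L$ with sides $R^{-2},R^{-3},\dots,\delta_*$, where $\delta_*\asymp_RN^{-1/2}$. Let $X_\square$ denote the center of a cube $\square$. Choose a smooth partition of unity $\zeta((X-X_\square)/\delta_*)$ indexed by the smallest cubes and supported in their doubles. For these cubes put
\[
\mathfrak m_\square(\xi)=\psi(\xi)\,\zeta\Big(\frac{X-X_\square}{\delta_*}\Big)\prod_j\beta_j(\eta_j/\theta_j)\,I(N\xi,H;b),\qquad F_\square=\mathfrak m_\square(D)f .
\]

We shall move cubes to the origin by rotation. Write $e^{-X_\square}e^X=e^{X'}\kappa$ with $X'\in\gk^L$ and $\kappa\in K_L$ close to $0$ and the identity. Then $\xi'=e^{-X_\square}\xi$ equals $e^{X'}\eta'$ with $\eta'=\kappa\eta$, and
\begin{equation}\label{rotate}
X'=X-X_\square+O(R^{-2}|X-X_\square|),\qquad|\eta'_j|=|\eta_j|,\qquad|\eta'-\xi_0|<R^{-2}.
\end{equation}

\begin{lem}\label{decouple}
We have
\[
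\Big\|\sum F_\square\Big\|_q\ll N^{d/2-d/q+\epsilon}\prod_j\theta_j^{m_j/q}\Big(\sum\|F_\square\|_q^q\Big)^{1/q}.
\]
\end{lem}

\begin{proof}
For a cube $\square$ of side $\delta>\delta_*$, let $F_\square$ be the sum over the smallest cubes that it contains. We pass from $\square$ to its children $\square'$. Put $J=\{j:\theta_j\le(\delta/R)^2\}$, and let $\Lambda:\p^L\to\gk^L$ be the inverse of $X\mapsto[X,\xi_0]$. Consider the surjective linear map
\[
\xi\mapsto(x,y)=\big(\delta^{-1}\Lambda\pr_{\p^L}\xi',\ \delta^{-2}\pr_{\p_J}\xi'\big).
\]
On the Fourier support of $F_\square$ we have
\[
\xi'=\eta'+[X',\eta']+\tfrac12[X',[X',\eta']]+O(\delta^3),
\]
where the first two terms lie in $\p_L$ and $\p^L$ respectively. By (\ref{rotate}) and $\delta\le R^{-2}$, this gives $x=X'/\delta+O(R^{-2})$ and $y=\mathbf Q_J(x)+O(R^{-2})$. On the Fourier support of $F_{\square'}$ we also have $x=(X_{\square'}-X_\square)/\delta+O(1/R)$. All these constants are independent of $R$ and $\delta$. If $R$ is large enough, Theorem \ref{gozz} and Lemma \ref{gamma} therefore give
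\[
\|F_\square\|_q\le R^{d(1-2/q)-2m_J/q+2\epsilon}\Big(\sum_{\square'}\|F_{\square'}\|_q^q\Big)^{1/q}.
\]
We iterate this. The product of the factors $R$ over all steps is $\asymp_RN^{1/2}$, and over the steps with $j\in J$ it is $\gg_R\theta_j^{-1/2}$. The lemma follows.
\end{proof}

From now on, constants may depend on $R$.

\begin{lem}\label{cap}
For each of the smallest cubes, $\|\mathfrak m_\square\|_{M_q}\ll N^{-d/2+\epsilon}\prod_j(N\theta_j)^{-m_j/q}$.
\end{lem}

\begin{proof}
Introduce linear coordinates by $\xi'=y+N^{-1/2}u$, where $y\in\p_L$ and $u\in\p^L$. Both are bounded on the support of $\mathfrak m_\square$. As functions of $\xi'$, the quantities $X'$ and $X-X_\square$ vanish on $\p_L$, and $\eta'-y$ vanishes there to second order. Hence
\begin{equation}\label{tame}
N^{1/2}X',\quad N^{1/2}(X-X_\square),\quad N(\eta'-y)
\end{equation}
are bounded, with all their derivatives, as functions of $(y,u)$.

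We have $I(N\xi,H;b)=I(N\eta',H;b(e^{X_\square}e^{X'}\cdot))$, and we apply Lemma \ref{descent} to this. The error term contributes $O(N^{-\infty})$ to the multiplier norm. By (\ref{tame}), we may replace $\eta'$ by $y$ in the phase and absorb the difference into the amplitude. As $N\theta_j\ge1$, the cutoff $\beta_j(\eta_j'/\theta_j)$ is a function of $(y,u,y_j/\theta_j)$ with bounded derivatives. The main term is therefore a sum over $w$ of multipliers
\[
N^{-d/2}\int_{K_1\times\dots\times K_s}e^{iN\langle y,\kappa wH\rangle}g(\kappa,y,u,y_1/\theta_1,\dots,y_s/\theta_s)\,d\kappa ,
\]
with $g(\kappa,y,u,z)$ in a bounded subset of $C_c^\infty$. If $N\theta_j$ exceeds a large constant, $g$ vanishes for $|z_j|\le1/4$.

Choose a cutoff $\psi_0(y,u)\prod\psi_j(z_j)$ equal to $1$ on the support of $g$, with $\psi_j$ vanishing near $0$ when $N\theta_j$ is large. Expand $g$ in a Fourier series in $(y,u,z)$, and in products of Laplace eigenfunctions $b_j$ on the $K_j$. The coefficients decay rapidly. Up to linear phases, which do not affect the norm, each term is a multiple of
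\[
N^{-d/2}\psi_0(y,u)\prod_j\psi_j(y_j/\theta_j)\,I_j(Ny_j,(wH)_j;b_j).
\]
Here $I_j$ is the integral attached to $\p_j$, and $(wH)_j$ is regular. As $r_j<r$ and $q\ge m_j+1$, the inductive hypothesis bounds the norm of the $j$th factor by $(N\theta_j)^{-m_j/q+\epsilon/s}$ times a fixed smooth norm of $b_j$. When $N\theta_j$ is bounded, the same estimate is trivial. Summing the series proves the lemma.
\end{proof}

Let $\widetilde\zeta_\square$ be a slight enlargement of the cutoff $\psi(\xi)\zeta((X-X_\square)/\delta_*)$, equal to $1$ on its support. These functions have bounded overlap, and by (\ref{tame}) their inverse Fourier transforms are bounded in $L^1$. Interpolation between $L^2$ and $L^\infty$ gives $\sum\|\widetilde\zeta_\square(D)f\|_q^q\ll\|f\|_q^q$. As $F_\square=\mathfrak m_\square(D)\widetilde\zeta_\square(D)f$, Lemmas \ref{decouple} and \ref{cap} and (\ref{count}) imply that
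\[
\Big\|\sum F_\square\Big\|_q\ll N^{-(d+m_1+\dots+m_s)/q+2\epsilon}\|f\|_q=N^{-m/q+2\epsilon}\|f\|_q .
\]
Summing over the $\theta_j$ completes the induction. \qed

\subsection{Proof of Theorem \ref{ray}}

Let $p_1=1+1/m$, whose dual exponent is $m+1$. Let $P_N$ be a smooth Littlewood--Paley projection to $|\xi|\sim N$, and put $M_if=\sup_{2^i\le t\le2^{i+1}}|A^0_{tH}f|$.

For $1\le t\le2$, Proposition \ref{smoothing} and duality show that $A^0_{tH}P_N$ has norm $\ll N^{-1/p_1+\epsilon}$ on $L^{p_1}$. Its $t$-derivative is $N$ times a finite sum of operators of the same form, with other $\psi$ and $b$. The inequality $\sup|F|^p\le|F(1)|^p+p\int_1^2|F|^{p-1}|F'|$ then bounds the norm of $M_0P_N$ on $L^{p_1}$ by $O(N^\epsilon)$. Proposition \ref{expansion} below and Lemma \ref{volume} give $I(\xi,H;b)\ll|\xi|^{-1}$, so the same argument gives the bound $O(N^{-1/2})$ on $L^2$. For $p_1<p\le2$ there is therefore $c>0$ such that
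\begin{equation}\label{local}
\|M_0P_Nf\|_p\ll N^{-c}\|f\|_p .
\end{equation}

We combine the scales by a form of the bootstrapping argument of \cite{NSW}. Let $\mathfrak A$ be the $L^p$ norm of $\sup_{|i|\le i_0}M_i$, which is finite by (\ref{local}). The map $(f_i)\mapsto(M_iP_{2^{-i}N}f_i)$ has norm $\ll N^{-c}$ on $L^p(\ell^p)$ by scaling. It has norm $\ll\mathfrak A$ on $L^p(\ell^\infty)$, by positivity and the Hardy--Littlewood inequality. Its norm on $L^p(\ell^2)$ is thus $\ll N^{-cp/2}\mathfrak A^{1-p/2}$.

We apply this to enlarged Littlewood--Paley pieces of $f$, use the square function inequality, and sum over dyadic $N\ge1$. The frequencies below $2^{-i}$ are controlled by the Hardy--Littlewood maximal function. We obtain $\mathfrak A\ll1+\mathfrak A^{1-p/2}$, so $\mathfrak A$ is bounded independently of $i_0$. Interpolation with $L^\infty$ covers $p>2$.

For the converse, let $\Sigma=\ga\cap H^\perp$, which has codimension $m+1$ in $\p$. With $u$ as in $\mathsection$\ref{sharp}, the restriction of $u(\dist(\cdot,\Sigma))$ to a large ball lies in $L^p$ for $p\le p_1$. Its average over any orbit that meets $\Sigma$ inside this ball is infinite. The map $(y,t,k)\mapsto y-t\,kH$ from $\Sigma\times\R\times K$ to $\p$ is a submersion at $(0,1,e)$, so the maximal function is infinite on an open set. \qed

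\section{Expansions of spherical functions}\label{spherical}

\subsection{Stationary Phase}

In this subsection $\g$ is semisimple. The descent to Levi subalgebras follows \cite{DKV}.

\begin{proof}[Proof of Lemma \ref{descent}]
The function $k\mapsto\langle\xi_0,kH\rangle$ is critical exactly when $kH\in\p_L$. As $H$ is regular, the critical set is a finite union of cosets $K_Lw$ with $w\in N_K(\ga)$. For $\eta$ near $\xi_0$, integration by parts shows that the complement of a neighbourhood of these cosets contributes to the error term.

Near $K_Lw$ we write $k=e^X\kappa w$ with $X\in\gk^L$ and $\kappa\in K_L$. Put $Y=\kappa wH\in\p_L$. As $[X,Y]\perp\p_L$, we have
\[
\langle\eta,kH\rangle=\langle\eta,Y\rangle-\tfrac12\langle[X,\eta],[X,Y]\rangle+O(|X|^3).
\]
Thus $X=0$ is a critical point for every $\eta\in\p_L$. When $\eta=\xi_0$, conjugating by $\kappa$ shows that the Hessian has eigenvalues proportional to $\alpha(\xi_0)\alpha(wH)$, for the roots with $\alpha(\xi_0)\ne0$. It is therefore uniformly nondegenerate for $\eta$ near $\xi_0$. We apply stationary phase with parameters in the $d$ variables $X$, and then integrate over the kernel of $K_L\to K_1\times\dots\times K_s$.
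\end{proof}

\begin{prop}\label{expansion}
Let $H$ vary in a compact regular set, and let $b=b(k,z)$ depend smoothly on a parameter $z$. For $\xi\in\ga$ we have
\[
I(\xi,H;b)=\sum_{w\in W}e^{i\langle\xi,wH\rangle}a_w(\xi,H,z),\qquad\partial^\beta_{H,z}a_w\ll_\beta V(\xi)^{-1/2},
\]
with constants depending only on bounds for the derivatives of $b$.
\end{prop}

\begin{proof}
We use induction on the rank. The claim is trivial if $|\xi|\le1$, and in particular in rank zero. Otherwise write $\xi=N\eta$ with $|\eta|=1$. We partition the unit sphere into finitely many Borel sets, on each of which Lemma \ref{descent} applies for some $\xi_0$.

In the integrals of that lemma, the $\mathfrak z$-component of the phase does not depend on $\kappa$. We apply the inductive hypothesis to $\p_1\oplus\dots\oplus\p_s$, including $H$ among the parameters of the amplitude. The Weyl group of $\mathfrak l$ is a subgroup of $W$ that fixes $\mathfrak z$, so the resulting phases have the required form. The amplitudes and their derivatives are $\ll N^{-d/2}V_L(\xi)^{-1/2}\ll V(\xi)^{-1/2}$, where $V_L$ is the product over the roots of $\mathfrak l$. The error term may be absorbed into any one amplitude.
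\end{proof}

\subsection{Proof of Theorem \ref{phi}}

Duistermaat \cite{Du} proves that a change of variable in $K$, depending analytically on $H$, converts the Iwasawa projection into the linear one. Consequently there is a smooth function $b$ on $K\times\ga$ such that
\[
\varphi_\nu(e^H)=\int_Ke^{i\langle\nu,kH\rangle}b(k,H)\,dk,\qquad\nu\in\ga_{\mathbb C}.
\]
Part (a) follows from Proposition \ref{expansion}, applied with $\xi=\tau\re\nu$, $z=H$, and the bounded family of amplitudes $b(k,\tau z)e^{-\tau\langle\im\nu,kz\rangle}$.

For (b) we use Harish-Chandra's expansion in the form given by Gangolli \cite{Ga}; see also \cite[Ch.~IV, $\mathsection$5]{He}. For generic $\nu$ and $H\in\ga^+$,
\begin{equation}\label{HC}
\varphi_\nu(e^H)=\prod_{\alpha\in\Delta^+}(2\sinh\alpha(H))^{-m_\alpha/2}\sum_{w\in W}\mathbf c(w\nu)e^{i\langle w\nu,H\rangle}\sum_\mu\gamma_\mu(w\nu)e^{-\mu(H)}.
\end{equation}
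Here $\mu$ runs over the nonnegative integer combinations of the simple roots, $\gamma_0=1$, and
\begin{equation}\label{recursion}
\big(|\mu|^2-2i\langle\mu,\nu\rangle\big)\gamma_\mu(\nu)=\sum_{\mu'\ne0}u_{\mu'}\gamma_{\mu-\mu'}(\nu).
\end{equation}
The $u_\mu$ do not depend on $\nu$, and $\sum|u_\mu|e^{-\mu(H)}$ converges on $\ga^+$.

We work in the tube $|\im\nu|\le|\rho|+1$. For all but finitely many $\mu\ne0$, the coefficient on the left of (\ref{recursion}) has modulus at least $1$ there. Let $\mathcal Z$ be a finite $W$-stable set of complex hyperplanes containing the zeros of the remaining coefficients, and the poles of $\mathbf c$ near the tube.

Suppose first that $\nu$ is at distance $\gg_\epsilon1$ from $\mathcal Z$. The Gindikin--Karpelevich formula and Stirling's formula give $\mathbf c(w\nu)\ll V(\re\nu)^{-1/2}$. All the coefficients in (\ref{recursion}) have modulus at least some $c_0>0$. If we choose $H_1\in\ga^+$ with $\sum_{\mu\neq0}|u_\mu|e^{-\mu(H_1)}\le c_0$, induction gives $|\gamma_\mu(w\nu)|\le e^{\mu(H_1)}$. For $T_0$ large, the inner sums in (\ref{HC}) are therefore bounded with all their derivatives on the region in (b). The first factor and its derivatives are $\ll e^{-\rho(H)}$. This proves (b) for such $\nu$, without the term $\epsilon|H|$.

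For general $\nu$, fix a unit vector $v\in\ga$ parallel to no member of $\mathcal Z$. The complex line $\nu+zv$ meets each member once. Among a fixed finite set of radii in $(0,\epsilon]$, there is thus one for which the circle about $\nu$ in this line stays at distance $\gg_\epsilon1$ from $\mathcal Z$. As $\varphi_\nu$ is entire in $\nu$, it is the average of (\ref{HC}) over this circle. Moving the factors $e^{iz\langle wv,H\rangle}$ into the amplitudes costs at most $e^{\epsilon|H|}$, which proves (b). \qed

\end{document}
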